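\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumerate,a4wide}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cd}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cyl}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conds*}{Conditions}

\title[Optimal cylindrical estimates]{Optimal cylindrical and convexity estimates for hypersurfaces moving by convex curvature functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal rate in the convexity and cylindrical estimates for closed hypersurfaces moving by a convex, degree one homogeneous function $F$ of the principal curvatures. The error $\eps F+C_\eps$ in the known estimates can be replaced by $CF/\log(e+F)$, as in the Hamilton--Ivey estimate for the Ricci flow, and neckpinch solutions show that no faster rate holds. For embedded solutions of the mean curvature flow we also find the optimal constants. In particular, $\kappa_1\geq-(\frac12+o(1))H/\log H$ as $H\to\infty$, in every dimension.
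\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected manifold of dimension $n\geq2$, and let $X:M\times[0,T)\to\R^{n+1}$ be a maximal family of smooth immersions satisfying
\begin{equation}\label{eq:CF}\tag{CF}
\pd_tX=-F\nu\,.
\end{equation}
Here $\nu$ is the outer normal, and $F=f(\kappa_1,\dots,\kappa_n)$ is a function of the principal curvatures $\kappa_1\leq\dots\leq\kappa_n$. We make the following assumptions on $f:\Gamma\to\R$ throughout.

\begin{conds*}\mbox{}
\begin{enumerate}[(i)]
\item $\Gamma\subset\R^n$ is an open, convex, symmetric cone containing the positive cone.\footnote{The proof of Theorem \ref{thm:main} uses this inclusion only to keep $\kappa/F$ in a compact subset of $\Gamma$. In \cite{AL} that property is taken from \cite[Lemma 2.4]{ALM}, so Theorem \ref{thm:main} covers the solutions treated there.}
\item $f$ is smooth, symmetric, positive and homogeneous of degree one, and $\pd f/\pd z_i>0$.
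\item $f$ is convex.
\end{enumerate}
\end{conds*}

Then $T<\infty$ and $\max F\to\infty$ as $t\to T$ (see \cite{AL}). The mean curvature flow is the case $F=H$, $\Gamma=\{H>0\}$.

For $0\leq m\leq n-1$, let $\cyl_m=(0,\dots,0,1,\dots,1)$, with $m$ zeros, be the curvature of the unit cylinder $\R^m\times S^{n-m}$. Whenever we refer to $m$ we assume that $\cyl_m\in\Gamma$, and we put $c_m:=f(\cyl_m)$ and
\[
\Sigma_k:=\kappa_1+\dots+\kappa_k-\frac{(k-m)_+}{c_m}F\,,\qquad k=1,\dots,n\,.
\]
Each $\Sigma_k$ vanishes on this cylinder. A solution is \emph{$(m+1)$-convex} if $\kappa_1+\dots+\kappa_{m+1}>0$ at $t=0$. The convexity estimate of Andrews--Langford--McCoy \cite{ALM} and the cylindrical estimate of Andrews--Langford \cite{AL} can be stated as follows.

\begin{thm}[\cite{ALM,AL}]\label{thm:old}
For each $\eps>0$ there is $C_\eps<\infty$ such that $\kappa_1\geq-\eps F-C_\eps$. If the solution is $(m+1)$-convex, $m\leq n-2$, then also $\Sigma_{m+1}\geq-\eps F-C_\eps$.
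\end{thm}

Our main result replaces these errors by an explicit rate, and applies to all of the $\Sigma_k$.

\begin{thm}[Logarithmic estimates]\label{thm:main}
For every solution of \eqref{eq:CF} there is a constant $C$, depending only on $f$ and the initial immersion, such that
\[
\kappa_1\geq-\frac{CF}{\log(e+F)}\quad\text{on }M\times[0,T)\,.
\]
If the solution is $(m+1)$-convex, then also
\[
\Sigma_k\geq-\frac{CF}{\log(e+F)}\quad\text{for }k=1,\dots,n\,.
\]
\end{thm}

The rate is optimal for every speed and every $m\geq1$. (For $m=0$ a power rate is known \cite{Hu84,An94}.) Put
\[
\gamma_k:=\min\Big\{k\,,\ \frac{m(n-k)}{n-m}\Big\}\,.
\]

\begin{thm}[Optimality of the rate]\label{thm:examples}
Let $1\leq m\leq n-1$ and $0<\alpha<\frac{n-m}{2c_m}$. There are an embedded, $(m+1)$-convex solution of \eqref{eq:CF} and a point $x_0\in M$ such that $F(x_0,t)\to\infty$ as $t\to T$ and
\[
\limsup_{t\to T}\Big(\frac{\log F}{F}\,\Sigma_k\Big)(x_0,t)\leq-\alpha\gamma_k\quad\text{for }k=1,\dots,n-1\,.
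\]
\end{thm}

Thus one can take $C_\eps=e^{C/\eps}$ for small $\eps$ in Theorem \ref{thm:old}, and in general $C_\eps$ must be at least $e^{c/\eps}$.

For the mean curvature flow, Theorem \ref{thm:examples} allows any $\alpha<\frac12$. We show that nothing worse occurs for embedded solutions. Recall that the arrival time $U$ is defined by $U(X(x,t))=t$.

\begin{thm}[Optimal constants]\label{thm:sharp}
Let $X$ be a closed, embedded solution of the mean curvature flow with $H>0$, and let $\lambda$ be the largest eigenvalue of $D^2U$. Then
\begin{equation}\label{eq:sharp1}
\limsup_{H\to\infty}\,\lambda\log H\leq\frac12\,,\qquad\text{and hence}\qquad\liminf_{H\to\infty}\frac{\log H}{H}\,\kappa_1\geq-\frac12\,.
\end{equation}
If the solution is $(m+1)$-convex, then
\begin{equation}\label{eq:sharp2}
\liminf_{H\to\infty}\frac{\log H}{H}\,\Sigma_k\geq-\frac{\gamma_k}{2}\quad\text{for }k=1,\dots,n\,.
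\end{equation}
\end{thm}

Let $h$ be the second fundamental form. For a tangent vector $V$ we have $H\,D^2U(V,V)=-h(V,V)$, while $-H\,D^2U(V-H\nu,V-H\nu)$ is Hamilton's Harnack expression \cite{Ha95b}. So \eqref{eq:sharp1} contains a Harnack inequality for non-convex solutions:
\[
\pd_tH+2\cd_VH+h(V,V)\geq-\Big(\frac12+o(1)\Big)\frac{H}{\log H}\big(H^2+|V|^2\big)\quad\text{as }H\to\infty\,.
\]
We do not determine the optimal constants for non-linear speeds or for immersed solutions. For these we obtain only the optimal rate.

For the mean curvature flow, the convexity estimate is due to Huisken--Sinestrari \cite{HS99} (see also White \cite{Wh} and Haslhofer--Kleiner \cite{HK}), and the first cylindrical estimate is in \cite{HS09}. Langford \cite{La17} proved a pinching principle for that flow which gives $\Sigma_k\geq-\eps H-C_\eps$ for all $k$. Local versions appear in \cite{La21,Ch}, and estimates for concave speeds in \cite{BH,LL,Ly}. All of these have errors of the type in Theorem \ref{thm:old}. To our knowledge Theorem \ref{thm:main} is new even for the mean curvature flow of surfaces. It is the analogue of the Hamilton--Ivey estimate \cite{Ha95a,Iv}, and the logarithm is what the known neckpinch asymptotics suggest \cite{AV,GS}.

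The proof of Theorem \ref{thm:main} follows Huisken's scheme of integral estimates and Stampacchia iteration \cite{Hu84}, and borrows from \cite{AL} the idea of summing a convex function over sets of principal curvatures. The Poincar\'e inequalities used in this scheme so far degenerate as the curvature approaches that of a cylinder. The new ingredient is Proposition \ref{prop:Poincare}, which does not degenerate there. Theorem \ref{thm:examples} uses an auxiliary function of the kind introduced by Friedman--McLeod \cite{FM}. Theorem \ref{thm:sharp} is proved by a blow-up argument based on the compactness theory of \cite{HK}.

\section{Preliminaries}\label{sec:prelims}

We compute in a principal frame and denote derivatives of functions of curvature by dots, so that $\dot F^{ij}=\dot f^i\delta^{ij}$. Put $L=\dot F^{ij}\cd_i\cd_j$, $|A|_F^2=\dot F^{ij}(A^2)_{ij}$ for a symmetric tensor $A$, and $|v|_F^2=\dot F^{ij}v_iv_j$ for a vector $v$. We work with
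\[
P:=\frac hF\,,\qquad\xi:=\cd\log F\,,\qquad N_{ij}:=\frac1F\ddot F(\cd_ih,\cd_jh)\,,\qquad\D:=\cd_t-L-2\dot F^{ij}\xi_i\cd_j\,,
\]
where $\cd_t$ is the covariant time derivative. The eigenvalues of $P$ are $p_i=\kappa_i/F$, and $f(p)=\sum_i\dot f^ip_i=1$. The standard equations (see \cite{An94,ALM})
\begin{equation}\label{eq:evolh}
\cd_th=\cd^2F+Fh^2=Lh+FN+|h|_F^2h\,,\qquad(\pd_t-L)F=|h|_F^2F
\end{equation}
give
\begin{equation}\label{eq:evolP}
\D P=N\,,\qquad\D\log F=|h|_F^2-|\xi|_F^2\,.
\end{equation}
By convexity of $f$ and the formula for the second derivative of a function of eigenvalues (see \cite[Lemma 2.1]{AL}), we have $\dot f^1\leq\dots\leq\dot f^n$, $N\geq0$, and
\begin{equation}\label{eq:N}
N_{ii}\geq\frac2F\,\frac{\dot f^i-\dot f^j}{\kappa_i-\kappa_j}(\cd_jh_{ii})^2\quad\text{if }\kappa_i\neq\kappa_j\,.
\end{equation}
For $i\neq j$ the Codazzi equation gives
\begin{equation}\label{eq:Codazzi}
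F^{-1}\cd_jh_{ii}=\cd_jP_{ii}+p_i\xi_j=\cd_iP_{ij}\,.
\end{equation}

\begin{lem}\label{lem:compact}
The vector $p$ remains in a compact set $\K\subset\Gamma$, which depends only on $f$ and on a compact subset of $\Gamma$ containing the initial values of $p$. The minimum of $p_1+\dots+p_{m+1}$ does not decrease.
\end{lem}
\begin{proof}
Take the convex hull of the symmetric matrices with eigenvalues in the given compact set, and add to it the cone of non-negative matrices. The result is a closed, convex, invariant set of matrices with eigenvalues in $\Gamma$. Since $\D P\geq0$, it is preserved by Hamilton's maximum principle \cite{Ha86}. Its intersection with $\{f=1\}$ is compact, because there the $p_i$ are bounded below and $f(1,\dots,1)\sum p_i\leq nf(p)$. The second claim follows from the same maximum principle.
\end{proof}

Hence $c\leq\dot f^i\leq C$ and $cF^2\leq|h|_F^2\leq CF^2$. Also, a smooth function of $P$ has gradient bounded by $C|\cd P|$, and
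\[
F^{-1}|\cd h|\leq C\,\Xi\,,\qquad|N|\leq C\,\Xi^2\,,\qquad\text{where }\ \Xi:=|\xi|+|\cd P|\,.
\]
Averaging over permutations shows that $H>0$ on $\Gamma$. Since $\pd_td\mu=-FH\,d\mu$, the area decreases. The minimum of $F$ does not decrease, so after rescaling we may assume in Sections \ref{sec:pinching} and \ref{sec:proof} that $F\geq e$.

We use Simons' identity in the following form.

\begin{lem}\label{lem:Simons}
Let $Z:=P^2-|P|_F^2P$. For every smooth symmetric tensor field $E$,
\[
\int F^2E\cdot Z\,d\mu=\int\Big(E\cdot N-\cd_k\big(F^{-1}\dot F^{kl}E^{ij}\big)\cd_lh_{ij}+\cd_i\big(F^{-1}E^{ij}\big)\cd_jF\Big)d\mu\,.
\]
\end{lem}
\begin{proof}
By \eqref{eq:evolh}, $F^2Z=N+F^{-1}(Lh-\cd^2F)$. Now integrate by parts.
\end{proof}

\section{Constructing the pinching function}\label{sec:pinching}

We treat two cases together:
\begin{enumerate}[(A)]
\item $k=1$ and $\beta=0$;
\item the solution is $(m+1)$-convex, $m<k<n$ and $\beta=(k-m)/c_m$.
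\end{enumerate}
For a set $I\subset\{1,\dots,n\}$ with $k$ elements and a symmetric matrix $A$, put $A_I=\sum_{i\in I}A_{ii}$. Write $p_I=P_I$ and $s_I=\beta-p_I$. The largest of the $s_I$ is $s:=s_{I_0}$, where $I_0=\{1,\dots,k\}$, and our aim is to prove that $s\leq C/\log F$. Fix $s_*$ such that $|s_I|\leq s_*$ on $\K$.

For a large parameter $K$, let
\[
\psi(r):=e^{-K/r}\,,\qquad\chi(r):=\psi(r)/r\qquad\text{for }r>0\,,
\]
and extend both by zero for $r\leq0$. If $K\geq6s_*$, then on $[-s_*,s_*]$ the functions $\psi,\psi',\psi'',\chi,\chi'$ are non-negative and non-decreasing, and for $r>0$
\begin{equation}\label{eq:psi}
\psi\psi''=\Big(1-\frac{2r}K\Big)\psi'^2\,,\qquad\chi=\frac{r\psi'}K\,,\qquad\chi^2=\frac{\psi\psi'}K\,,\qquad\chi'\leq\frac{\psi'}r\leq\frac{2r\psi''}K\,.
\end{equation}
The constants $c,C>0$ below are independent of $K$, and of the parameters $a,\Lambda$ of Section \ref{sec:proof}.

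We define the pinching function $\Psi$ and an associated tensor $B$ by
\[
\Psi:=\sum_I\psi(s_I)\,,\qquad B:=\operatorname{diag}(B^1,\dots,B^n)\,,\quad B^i:=\sum_{I\ni i}\chi(s_I)\,.
\]
Both are smooth functions of $P$; indeed, $-B$ is the derivative of $\sum_I\int_0^{s_I}\chi$. Let $g[r,r']$ denote the divided difference of a function $g$, with $g[r,r]=g'(r)$. Define the quadratic form
\[
Q_g(A):=\sum_Ig'(s_I)A_I^2+\sum_{i\neq j}\sum_Jg[s_{J\cup\{i\}},s_{J\cup\{j\}}]A_{ij}^2\,,
\]
where $J$ runs over the $(k-1)$-element sets containing neither $i$ nor $j$. We write $Q_g(\cdot,\cdot)$ for its polarisation. The second derivative formula gives $\ddot\Psi=Q_{\psi'}$ and $\cd_lB\cdot A=-Q_\chi(\cd_lP,A)$. By \eqref{eq:psi},
\begin{equation}\label{eq:Qcompare}
0\leq Q_\chi\leq\frac{2s_+}KQ_{\psi'}\,.
\end{equation}
From \eqref{eq:evolP} we obtain
\begin{equation}\label{eq:evolPsi}
-\D\Psi=\sum_l\dot f^lQ_{\psi'}(\cd_lP)+\sum_I\psi'(s_I)N_I\geq c\,\G\,,\qquad\G:=\sum_lQ_{\psi'}(\cd_lP)+\sum_I\psi'(s_I)N_I\,.
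\end{equation}

In case (A), let $\eta\equiv1$. In case (B), let $\eta=\eta(P)\in[0,1]$ be a smooth invariant function which equals $1$ near the matrices with eigenvalues $\cyl_m/c_m$ and is supported in a small neighbourhood of them, independent of $K$. We first show that $\G$ controls enough components of $\xi$.

\begin{lem}\label{lem:xi}
On the support of $\eta$, for every $I$,
\begin{equation}\label{eq:xi}
\psi'(s_I)\Big(p_I^2|\xi|^2+\sum_{i\in I}\xi_i^2\Big)\leq C\G\,.
\end{equation}
In case (B) we have moreover $\psi'(s)|\xi|^2\leq C\G$ there.
\end{lem}
\begin{proof}
Let $s_I>0$. Then $\psi''(s_I)\geq c\psi'(s_I)$, and $\psi'[s_I,r]\geq\psi'[s_I,-s_*]\geq c\psi'(s_I)$ for $|r|\leq s_*$. Therefore
\[
\psi'(s_I)R_I^2\leq C\G\,,\qquad\text{where }\ R_I^2:=\sum_l(\cd_lP)_I^2+\sum_{i\in I,\,j\notin I}|\cd P_{ij}|^2+N_I\,.
\]
If $j\notin I$, summing \eqref{eq:Codazzi} over $i\in I$ gives $|p_I\xi_j|\leq CR_I$. If $j\in I$, then
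\[
\xi_j=\sum_i\dot f^i\frac{\cd_jh_{ii}}F=\sum_{i\notin I}\dot f^i\cd_iP_{ij}+\sum_{i\in I}(\dot f^i-\dot f^j)\frac{\cd_jh_{ii}}F+\dot f^j\big((\cd_jP)_I+p_I\xi_j\big)\,.
\]
By \eqref{eq:N}, the second sum on the right is bounded by $CN_I^{1/2}$. So $|(1-\dot f^jp_I)\xi_j|\leq CR_I$.

In case (A) we have $p_I<0$, and \eqref{eq:xi} follows. In case (B) take $I=I_0$. At $\cyl_m/c_m$ we have $p_{I_0}=(k-m)/c_m>0$ and $\dot f^j\leq\dot f^n=c_m/(n-m)$, so $1-\dot f^jp_{I_0}\geq\frac{n-k}{n-m}>0$. Both factors are therefore bounded below on the support of $\eta$. This gives $\psi'(s)|\xi|^2\leq C\G$, which implies \eqref{eq:xi}.
\end{proof}

The next lemma is the key estimate. Every gradient term produced by $B$ in Lemma \ref{lem:Simons} gains a factor $K^{-1/2}$, however small $s$ may be.

\begin{lem}\label{lem:gradient}
On the support of $\eta$,
\begin{gather}
F^{-1}\sum_l|B\cdot\cd_lh|+|B\xi|\leq CK^{-1/2}(\Psi\G)^{1/2}\,,\label{eq:B1}\\
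B\cdot N+F^{-1}\sum_l|\cd_lB\cdot\cd_lh|+|\Div B\cdot\xi|\leq CK^{-1/2}\G\,.\label{eq:B2}
\end{gather}
\end{lem}
\begin{proof}
We may assume $s>0$. The left side of \eqref{eq:B1} is at most
\[
C\sum_I\chi(s_I)\Big(\sum_l|(\cd_lP)_I|+|p_I||\xi|+\sum_{i\in I}|\xi_i|\Big)\,.
\]
So \eqref{eq:B1} follows from $\chi^2=\psi\psi'/K$, $\psi'\leq C\psi''$ and \eqref{eq:xi}.

Since $\chi=r\psi'/K$, we have $B\cdot N\leq C\G/K$. Next,
\[
-F^{-1}\cd_lB\cdot\cd_lh=Q_\chi(\cd_lP)+\sum_I\chi'(s_I)(\cd_lP)_I\,p_I\xi_l\,.
\]
The first term is at most $C\G/K$ by \eqref{eq:Qcompare}. The second is bounded by $CK^{-1/2}\G$, by \eqref{eq:xi} and $\chi'^2\leq2\psi'\psi''/K$.

It remains to estimate $\Div B\cdot\xi=-\sum_lQ_\chi(\cd_lP,e_l\odot\xi)$, where $\odot$ is the symmetric product. In case (B), the Cauchy--Schwarz inequality, \eqref{eq:Qcompare} and Lemma \ref{lem:xi} give
\[
|\Div B\cdot\xi|^2\leq C\,\frac sK\,\G\,\chi'(s)|\xi|^2\leq\frac CK\,\G\,\psi'(s)|\xi|^2\leq\frac CK\,\G^2\,.
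\]
In case (A), $\Div B\cdot\xi=-\sum_{i,j}\chi[s_i,s_j]\cd_iP_{ij}\,\xi_j$, and only terms with $\max\{s_i,s_j\}>0$ contribute. If $s_i\leq s_j$, then \eqref{eq:psi} and \eqref{eq:xi} give
\[
\chi[s_i,s_j]^2\xi_j^2\leq\frac{2s_j}K\psi'[s_i,s_j]\,\chi'(s_j)\xi_j^2\leq\frac CK\psi'[s_i,s_j]\,\G\,,
\]
so the term is bounded by $CK^{-1/2}\G$. If $s_i>s_j$, then \eqref{eq:Codazzi} gives $s_i|\xi_j|\leq|\cd_iP_{ij}|+|\cd_jP_{ii}|$. The term is then bounded by
\[
\frac2K\psi'[s_i,s_j]\,|\cd_iP_{ij}|\big(|\cd_iP_{ij}|+|\cd_jP_{ii}|\big)\leq\frac CK\G\,,
\]
because $\psi'[s_i,s_j]\leq\psi''(s_i)$.
\end{proof}

We turn to the zero order term. Write $p_1^-=\max\{-p_1,0\}$.

\begin{lem}\label{lem:Z}
In case (A), $B\cdot Z\geq c\Psi$. In case (B), for $K$ large,
\[
-B\cdot Z\geq c\Psi-C\chi(s)p_1^-\quad\text{on the support of }\eta\,,
\]
and $|Z|\geq c$ wherever $s\geq0$ and $\eta<1$.
\end{lem}
\begin{proof}
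In case (A), $B\cdot Z=\sum_i\chi(s_i)(p_i^2+|P|_F^2s_i)\geq|P|_F^2\Psi$.

In case (B), $Z$ vanishes only if $p=\cyl_j/c_j$ for some $j$, and $j\leq m$ by Lemma \ref{lem:compact}. Suppose $j<m$. Then $\cyl_j/(n-j)$ is an average of permutations of $\cyl_m/(n-m)$, so $c_j/(n-j)\leq c_m/(n-m)$. Also $\frac{k-j}{n-j}>\frac{k-m}{n-m}$. Hence $s<0$ at $\cyl_j/c_j$, and the last claim follows by compactness.

Using $\sum_j\dot f^jp_j=1$ we find
\begin{equation}\label{eq:BZ}
-B\cdot Z=\sum_{i<j}\big(B^i\dot f^j-B^j\dot f^i\big)p_ip_j(p_j-p_i)\,,
\end{equation}
and for $i<j$ we have $0\leq c(B^i-B^j)\leq B^i\dot f^j-B^j\dot f^i\leq C\chi(s)$. The negative terms in \eqref{eq:BZ} thus sum to at least $-C\chi(s)p_1^-$.

Let $s>0$. Since $s$ is Lipschitz and vanishes at $\cyl_m/c_m$, and $f(p)=1$, we have $s\leq C(\max_{i\leq m}|p_i|+p_n-p_{m+1})$. So one of $p_1^-$, $p_m$ and $p_n-p_{m+1}$ is at least $cs$ (the last one, if $m=0$). If $p_1^-\geq cs$ there is nothing to prove, as $\Psi\leq Cs\chi(s)$. Otherwise $p_ip_n(p_n-p_i)\geq cs$ for $i=m$ or $i=m+1$. As $i\in I_0$ and $n\notin I_0$,
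\[
B^i-B^n\geq\chi(s)-\chi\big(s-(p_n-p_i)\big)\geq\chi(s)-\chi((1-c)s)\geq\tfrac12\chi(s)
\]
for $K$ large. The pair $(i,n)$ then contributes at least $cs\chi(s)\geq c\Psi$ to \eqref{eq:BZ}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $\sigma$ with $p_n\leq\sigma$ on $\K$, and put $\omega=|\sigma\,\mathrm{Id}-P|^2$. Then $\omega$ is bounded, and $\D\omega\leq-c|\cd P|^2$ by \eqref{eq:evolP}. For $1\leq a\leq\Lambda$ define
\[
w:=F^ae^{\Lambda\omega}\,,\qquad v:=w\Psi\,,\qquad\E:=\frac{|\cd v|^2}v+v\big(a|\xi|^2+\Lambda|\cd P|^2\big)+\frac{w\G}\Lambda\,.
\]
Where $\Psi=0$, all derivatives of $v$ vanish and we set $\E=0$.

\begin{lem}\label{lem:evolv}
There is $a_0$ such that, if $a_0\leq a\leq\Lambda$ and $K\geq C\Lambda$, then
\[
\pd_tv\leq\Div(\dot F\cd v)+CaF^2v-c\,\E\,.
\]
\end{lem}
\begin{proof}
Where $\Psi>0$ we have
\[
\D v=v\,\D\log w+w\Big(\D\Psi+\frac{|\cd\Psi|_F^2}\Psi\Big)-\frac{|\cd v|_F^2}v\,,\qquad\D\log w\leq CaF^2-c\big(a|\xi|^2+\Lambda|\cd P|^2\big)\,.
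\]
The first identity in \eqref{eq:psi}, the Cauchy--Schwarz inequality and \eqref{eq:evolPsi} give $-\D\Psi\geq(1-2s_*/K)|\cd\Psi|_F^2/\Psi$. Let $\delta\in(0,1)$ and $K\geq2s_*/\delta$. Apply this bound to $(1-\delta)\D\Psi$, and \eqref{eq:evolPsi} to $\delta\D\Psi$. This yields
\begin{align*}
w\Big(\D\Psi+\frac{|\cd\Psi|_F^2}\Psi\Big)&\leq-c\delta w\G+2\delta v|\cd\log\Psi|_F^2\\
&\leq-c\delta w\G+4\delta\frac{|\cd v|_F^2}v+C\delta v\big(a^2|\xi|^2+\Lambda^2|\cd P|^2\big)\,.
\end{align*}
Taking $\delta$ to be a small multiple of $1/\Lambda$, we obtain $\D v\leq CaF^2v-c\E$. Finally, $\D v$ differs from $\pd_tv-\Div(\dot F\cd v)$ by at most $C\Xi|\cd v|\leq Ca^{-1/2}\E$, which is absorbed if $a_0$ is large.
\end{proof}

We prove case (A) first. In case (B) we may therefore assume that $p_1^-\leq C/\log F$.

\begin{prop}\label{prop:Poincare}
If $K$ is large, depending on $a$, then
\[
\int F^2v\,d\mu\leq C\big(\Lambda^{-1/2}+\Lambda^2K^{-1/2}\big)\int\E\,d\mu+C_\Lambda\,.
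\]
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:Simons} with $E=\eta wB$. A derivative falling on $\eta$, $w$, $F^{-1}$ or $\dot F$ costs a factor of at most $C\Lambda\Xi$, and these terms are estimated by \eqref{eq:B1}. The other terms are estimated by \eqref{eq:B2}. Thus
\[
\Big|\int\eta wF^2B\cdot Z\,d\mu\Big|\leq C\Lambda K^{-1/2}\int w\big(\G+\Psi\Xi^2\big)d\mu\leq C\Lambda^2K^{-1/2}\int\E\,d\mu\,.
\]
By Lemma \ref{lem:Z}, this settles case (A).

In case (B), the error $C\chi(s)p_1^-$ in Lemma \ref{lem:Z} is at most $\frac c2\Psi$ unless $s\leq Cp_1^-\leq C_1/\log F$. At such points $\chi(s)\leq CF^{-K/(2C_1)}$, so $wF^2\chi(s)\leq C_\Lambda$ if $K\geq2C_1(a+2)$. Since the area is bounded, we obtain the required estimate for $\int\eta F^2v$.

For the remainder, apply Lemma \ref{lem:Simons} with $E=(1-\eta)vZ/|Z|^2$, which is smooth by Lemma \ref{lem:Z}. Since $p_{n-1}\geq p_{m+1}\geq c$, \eqref{eq:Codazzi} gives $\Xi\leq C|\cd P|$. Hence
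\[
\int(1-\eta)F^2v\,d\mu\leq C\int\big(|\cd v|+v|\cd P|\big)|\cd P|\,d\mu\leq C\Lambda^{-1/2}\int\E\,d\mu\,.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:integral}
For every $a\geq a_0$ and all sufficiently large $K$, $\ \sup_{t<T}\int F^a\Psi\,d\mu<\infty$.
\end{cor}
\begin{proof}
Given $a$, choose $\Lambda$ and then $K$ so that $a(\Lambda^{-1/2}+\Lambda^2K^{-1/2})$ is small. Lemma \ref{lem:evolv} and Proposition \ref{prop:Poincare} then bound $\frac d{dt}\int v\,d\mu$ from above, and $T<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $a=\Lambda=a_0$, and put $g=F^2v$ and $q=n+2$. Fix $K$ so large that Lemma \ref{lem:evolv} holds and Corollary \ref{cor:integral} holds with exponent $q(a_0+2)$. Constants may now depend on $K$. Since $\Psi$ is bounded, $g\in L^q(M\times[0,T))$.

For $l\geq\max v(\cdot,0)$, let $z=(v-l)_+$, and let $A_l$ be the space-time measure of $\{v>l\}$. By Lemma \ref{lem:evolv} and $H^2z^2\leq Cgz$,
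\[
\sup_t\int z^2+\iint\big(|\cd z|^2+H^2z^2\big)\leq C\iint gz\,.
\]
Let $r=2+2/n$. H\"older's inequality and the Michael--Simon inequality \cite{MS} for $z^2$ give, at each time,
\[
\int z^r\leq\|z\|_2^{2/n}\|z^2\|_{\frac n{n-1}}\leq C\|z\|_2^{1+2/n}\Big(\int\big(|\cd z|^2+H^2z^2\big)\Big)^{1/2}\,.
\]
In space-time norms, therefore, $\|z\|_r^2\leq C\iint gz\leq C\|z\|_rA_l^{1-1/q-1/r}$. (We work on $[0,T']$ with $T'<T$; the constants do not depend on $T'$.) Hence $(l'-l)^rA_{l'}\leq CA_l^{\,r-r/q-1}$ for $l'>l$. The last exponent exceeds $1$ because $q>n+1$. Stampacchia's lemma now gives $v\leq C$.

Wherever $s>0$, this means $K/s\geq a_0\log F-C$. As $s$ is bounded, $s\leq C/\log F$. Case (A) gives the estimate for $\kappa_1$, and so for $\Sigma_k$ with $k\leq m$. Case (B) gives it for $m<k<n$. Finally, convexity gives $c_m\geq\dot f(p)\cdot\cyl_m$, and summation by parts yields
\[
0\leq F\Big(1-\frac{\dot f(p)\cdot\cyl_m}{c_m}\Big)=\dot f^n\Sigma_n-\sum_{k<n}\big(\dot f^{k+1}-\dot f^k\big)\Sigma_k\,.
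\]
So the case $k=n$ follows from the others.
\end{proof}

\section{Proof of Theorem \ref{thm:examples}}

We consider hypersurfaces $\{|y|=r(|x|)\}$, where $(x,y)\in\R^m\times\R^{n-m+1}$. Write $\rho=|x|$, $q=r'$ and $W^2=1+q^2$. The flow preserves the symmetry and becomes
\begin{equation}\label{eq:graph}
r_t=-WF=-f\Big(-\frac{q'}{W^2},\,-\frac q\rho,\dots,-\frac q\rho,\,\frac1r,\dots,\frac1r\Big)\,,
\end{equation}
with $m-1$ entries of the second kind and $n-m$ of the third. Let $f_1,f_2,f_3$ be the corresponding partial derivatives of $f$. Put
\[
b:=\alpha c_m<\frac{n-m}2\,,\qquad\ell:=\log\frac1r\,,\qquad\phi(r):=\frac b{r\ell}\,.
\]

\subsection*{The initial data}
Let $\zeta$ be a cutoff function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For small $R$ and $\delta$, solve $r'=2\zeta(\rho/R)\rho\phi(r)$ with $r(0)=\delta$. Then $r$ is small. On $[0,2R]$ we have $b\rho^2=\int_\delta^ru\log(1/u)\,du\leq r^2\ell$. It follows that $q^2$, $rq/\rho$ and $rq'$ are $O(1/\ell)$ everywhere. At a large value of $\rho$, close the profile with a slightly smoothed quarter circle.

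Up to scale and order, the curvatures lie as close as we wish to the segment from $\cyl_m$ to $\cyl_{m-1}$. They therefore lie in $\Gamma$ and are $(m+1)$-convex. We fix $R$ and let $\delta\to0$. The set $\K$ can be chosen independent of $\delta$, and the initial hypersurfaces converge smoothly away from $\rho=0$.

For a unit vector $e$, the functions $X\cdot e$ and $\nu_e:=\nu\cdot e$ satisfy $(\pd_t-L)X\cdot e=0$ and $(\pd_t-L)\nu_e=|h|_F^2\nu_e$. By symmetry and the maximum principle, the half of $M$ on which $X\cdot e>0$ does not change when $e$ lies in either factor. When $e\in\R^{n-m+1}$, we also have $\nu_e>0$ on this half. So the solution remains an embedded graph $|y|=r(\rho,t)$. At $\rho=0$ we have $r_t=-F\leq-c/r$, and hence $T\leq C\delta^2$.

\subsection*{The region $\rho\geq R$}
We use the interior estimate of Ecker--Huisken \cite{EH}, in the following form. Take a point $z=(x,y)$ of the initial hypersurface with $|x|=R$, and let $e=y/|y|$. Choose $d>0$, independent of $\delta$, so that $B_{2d}(z)$ lies in the half-space $\{X\cdot e>0\}$, and so that $\nu_e\geq\frac12$ and $F\leq1/d$ initially in this ball.

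The function $\vartheta=2d^2-|X-z|^2-C_0t$ satisfies $(\pd_t-L)\vartheta\leq0$ if $C_0\geq2\sup\tr\dot F$. Since $\nu_e>0$ in the ball, the maximum principle gives $8d^2\nu_e\geq\vartheta+2d^2$ there. In particular $\nu_e\geq\frac14$ where $\vartheta>0$. At a new positive maximum of $\vartheta F/(\nu_e-\frac18)$ on $\{\vartheta>0\}$ we find
\[
0\leq-\frac18|h|_F^2+CF\frac{|\cd\vartheta|}\vartheta+C\frac{|\cd\vartheta|^2}{\vartheta^2}\,,
\]
so $\vartheta F\leq Cd$. Thus $F\leq C/d$ in $B_d(z)$ for $t\leq cd^2$.

For small $\delta$ we conclude that, on $[0,T)$, the solution near $\rho=R$ has bounded curvature and moves by $O(\delta^2)$. By interpolation it stays $C^1$-close to its initial position. The maximum principle for $(\pd_t-L)F\leq CF^3$ then bounds $F$ on the whole region $\rho\geq R$.

\subsection*{The neck}
We claim that $j:=q/\rho-\phi(r)$ stays positive for $0\leq\rho\leq R$. It is a smooth even function of $\rho$, equal to $\phi$ initially, and positive at $\rho=R$ by the previous step. Write $g=q/\rho$. Differentiating \eqref{eq:graph} and using Euler's identity, we find
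\[
j_t=\frac{f_1}{W^2}\Big(j''+\frac{2j'}\rho\Big)+(m-1)f_2\frac{j'}\rho+\frac{f_1}{W^2}\Big[\phi''q^2+2\phi'g-\frac{2gq'^2}{W^2}\Big]+(n-m)f_3\frac{g+r\phi'}{r^2}\,.
\]
At a first zero of $j$, the terms containing $j''$ and $j'/\rho$ are non-negative, $g=\phi$, and $q'=\phi+q^2\phi'/\phi$. By the Cauchy--Schwarz inequality, $q'^2\leq W^2(\phi^2+q^2\phi'^2/\phi^2)$. Since $1/\phi$ is concave, $\phi''\geq2\phi'^2/\phi$. Also $\phi'\geq-\phi/r$. So the square bracket is at least $-2\phi^2(1/r+\phi)$. Moreover $-q'/W^2\leq1/r$, so $f_1\leq f_3$ by convexity of $f$. Altogether
\[
j_t\geq\frac{bf_1}{r^3\ell^2}\Big(n-m-2b\big(1+\tfrac b\ell\big)\Big)>0\,,
\]
provided $R$ was chosen small enough. This contradiction proves the claim.

In particular $r(\cdot,t)$ is increasing on $[0,R]$. Differentiating \eqref{eq:graph} in time shows that $WF$ satisfies a linear parabolic equation on $\{|x|\leq R\}$, with zero order coefficient at most $C/r^2$. If $r(0,t)$ were bounded below, $F$ would be bounded everywhere, which is impossible. So $r(0,t)\to0$ as $t\to T$.

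At $\rho=0$ we have $r\kappa=(-\tau,\dots,-\tau,1,\dots,1)$, with $m$ entries $-\tau$, where $\tau=rr''\geq b/\ell$. Hence $c\leq rF\leq c_m$. By convexity,
\[
rF\geq c_m-m\tau\dot f^1(\cyl_m)\geq c_m\Big(1-\frac{m\tau}{n-m}\Big)\,.
\]
It follows that $r\Sigma_k\leq-\gamma_k\tau$, and so $\Sigma_k/F\leq-\alpha\gamma_k/\ell$. Since $\log F=\ell+O(1)$, the theorem is proved.\qed

\section{Proof of Theorem \ref{thm:sharp}}

Now $F=H$, $N=0$ and $\D=\pd_t-\Delta-2\xi\cdot\cd$. We use three known facts.
\begin{enumerate}[(a)]
\item Suppose $H(q_i)\to\infty$. Rescale parabolically so that $q_i$ is the space-time origin and $H(q_i)=1$. Then a subsequence converges in $C^\infty_{\rm loc}$, for $t\leq0$, to a convex ancient solution which has $H>0$ and sweeps out $\R^{n+1}$ (\cite{An12} and \cite[Theorems 1.12 and 1.14]{HK}).
\item A convex ancient solution has concave arrival time (\cite{Wa} and \cite[Proposition 3.2]{BLL}).
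\item A convex ancient solution of curve shortening flow which sweeps out the plane is a shrinking circle \cite{Wa,BLT}.
\end{enumerate}
The Hessian $D^2U$ is scale invariant, so (a) and (b) give $\limsup_{H\to\infty}\lambda\leq0$.

The arrival time satisfies $DU=-\nu/H$ and $(\delta^{ij}-U_iU_j/|DU|^2)U_{ij}=-1$. The linearisation of this equation is
\[
u\mapsto(\delta^{ij}-\nu^i\nu^j)u_{ij}+2\xi\cdot Du=-\D u\,.
\]
Let $e$ be a constant unit vector, and put $Y=DU_e=Y^\top+Y_\nu\nu$. Differentiating the equation once and twice in the direction $e$ gives $\D U_e=0$ and
\begin{equation}\label{eq:Uee}
\D U_{ee}=4H\,D^2U_e(Y^\top,\nu)+2H^2\Big(2Y_\nu D^2U(Y^\top,\nu)+|Y^\top|^2D^2U(\nu,\nu)-D^2U(Y^\top,Y^\top)\Big)\,.
\end{equation}
We have $D^2U_e(Y^\top,\nu)=\Div(Y_\nu Y^\top)-Y_\nu\Delta U_e-h(Y^\top,Y^\top)$ and $\Delta U_e=-HY_\nu-2\xi\cdot Y$. So, on any set where $h$, $\xi$ and $D^2U$ are bounded,
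\begin{equation}\label{eq:Ueediv}
\D U_{ee}=\Div(4HY_\nu Y^\top)+O(|Y|^2)\,.
\end{equation}

\begin{proof}[Proof of \eqref{eq:sharp1}]
It suffices to show, for each $\theta\in(0,1)$, that $\frac1{2\lambda}-\theta\log H$ is bounded below on $\{\lambda>0\}$. Suppose it is not.

\emph{Step 1: choice of points.} Let $\varphi_i=\theta\log H+i|P|^2$. Since $|P|$ is bounded, $\frac1{2\lambda}-\varphi_i$ is also unbounded below. Let $q_i$ minimise it over $\{\lambda>0\}\cap\{t\leq t_i\}$. By taking $t_i$ close to $T$ we can make $H(q_i)$ as large as we like. We may thus assume that $H(q_i)\geq i$ and $0<\eps_i:=\lambda(q_i)\leq i^{-3}$.

Rescale as in (a). From now on we work on compact subsets of the limit, pass to subsequences freely, and often omit the index $i$. Minimality gives
\[
\lambda\leq\bar\lambda:=\frac\eps{1+2\eps(\varphi-\varphi(q_i))}=(1+o(1))\eps\,,
\]
with equality at $q_i$. Since $\D|P|^2=-2|\cd P|^2$ and $\eps|\cd\varphi|^2\to0$,
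\begin{equation}\label{eq:barrier}
\eps^{-2}\D\bar\lambda=(4+o(1))\,i|\cd P|^2-2\theta\big(|h|^2-|\xi|^2\big)+o(1)\,.
\end{equation}

\emph{Step 2: compactness.} Let $e$ be a unit eigenvector of $D^2U(q_i)$ with eigenvalue $\eps$, and put $z_i:=\eps^{-2}(\bar\lambda-U_{ee})$. Then $z_i\geq0$ and $z_i(q_i)=0$. The matrix $\bar\lambda\,\mathrm{Id}-D^2U$ is non-negative and bounded, so $|\bar\lambda e-Y|^2\leq C\eps^2z_i$. Hence $|Y|^2\leq C\eps^2(1+z_i)$. By \eqref{eq:Ueediv} and \eqref{eq:barrier},
\begin{equation}\label{eq:z}
\D(1+z_i)\geq\Div\big((1+z_i)\mathbf b_i\big)-C(1+z_i)+i|\cd P|^2
\end{equation}
with uniformly bounded vector fields $\mathbf b_i$.

The weak Harnack inequality \cite{Tr} bounds the $L^1$ norm of a non-negative supersolution of such an equation, on a parabolic cylinder, by a constant times its infimum on a later cylinder. Applying it along chains of cylinders starting from $q_i$, we find that $z_i$ is bounded in $L^1_{\rm loc}(\{t<0\})$. This has three consequences on $\{t<0\}$.

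First, $z_i$ converges to a locally finite measure $z\geq0$. Second, $Y/\eps=D(U_e/\eps)$ is bounded in $L^2_{\rm loc}$ and $\D U_e=0$. By interior estimates, after subtracting constants, $U_e/\eps$ converges smoothly to a function $u$ with $\D u=0$. Third, testing \eqref{eq:z} with a cutoff function bounds $i\iint|\cd P|^2$ locally. So $\cd P\equiv0$ on the limit flow.

If $P$ has rank at least two on the limit, then \eqref{eq:Codazzi} gives $\xi=0$, so $h$ is parallel. If it has rank one, the limit splits as the product of a curve and $\R^{n-1}$, and (c) applies. Either way the limit is a shrinking round cylinder $\R^{n-d}\times S^d$. On it, $D^2U=-\pi/d$, where $\pi$ is the projection onto the factor $\R^{d+1}$. The limit of the vectors $e$, again denoted by $e$, satisfies $\pi e=0$.

\emph{Step 3: the limit inequality.} Evaluate $\bar\lambda\,\mathrm{Id}-D^2U\geq0$ on $e+\eps V$, for a continuous vector field $V$, and divide by $\eps^2$. In the limit we obtain
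\[
z\geq2(Du-e)\cdot V-\frac{|\pi V|^2}d\,.
\]
As $z$ is locally finite, $Y':=Du-e$ takes values in $\R^{d+1}$. In particular $u_e\equiv1$. Choosing $V=dY'$ gives $z\geq d|Y'|^2$.

On the cylinder, $\xi=0$ and $|h|^2=H^2/d$. Passing to the limit in \eqref{eq:Uee} and \eqref{eq:barrier}, and using $D^2u(e,\cdot)=0$, we obtain in the sense of distributions
\[
\D z\geq2(1-\theta)\frac{H^2}d-4H\,D^2u(Y'^\top,\nu)\,.
\]
For a constant vector $V\in\R^{d+1}$ we have $D_V\nu=\frac HdV^\top$. Differentiating $(\delta^{ij}-\nu^i\nu^j)u_{ij}=0$ therefore gives $\D u_V=-\frac{2H}dD^2u(V^\top,\nu)$, and so
\[
\D\big(d|Y'|^2\big)=-4H\,D^2u(Y'^\top,\nu)-2d|\cd Y'|^2\,.
\]
Hence $\hat z:=z-d|Y'|^2$ is non-negative and satisfies
\[
(\pd_t-\Delta)\hat z\geq2(1-\theta)\frac{H^2}d=\frac{1-\theta}{d/2-t}\qquad\text{for all }t<0\,.
\]
Average over $S^d$ and mollify. We obtain a smooth function $\tilde z\geq0$ on $\R^{n-d}\times(-\infty,-1]$ with $(\pd_t-\Delta)\tilde z\geq c/|t|$. The minimum principle gives $\tilde z(0,-1)\geq c\log|t_0|$ for every $t_0<-1$, which is absurd.
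\end{proof}

\begin{proof}[Proof of \eqref{eq:sharp2}]
For $k\leq m$ the claim follows from \eqref{eq:sharp1}, and $\Sigma_n=0$. So let $m<k<n$, $\beta=\frac{k-m}{n-m}$ and $s=-\Sigma_k/H$. By Theorem \ref{thm:main}, $\gamma:=\limsup_{H\to\infty}s\log H$ is not $+\infty$. Suppose that $\gamma>\gamma_k/2$.

Choose points $q_i$ which realise the upper limit, put $\eps_i=1/\log H(q_i)$, and rescale as in (a). Fix a small smooth neighbourhood $\Omega$ of the base point in the limit, and use it to parametrise the approximating flows. On $\overline\Omega\times[-1,0]$ we have
\[
\bar s:=\max s=(\gamma+o(1))\eps_i\,,\qquad p_1\geq-\big(\tfrac12+o(1)\big)\eps_i\,.
\]
Let $\mathcal A$ be the set of symmetric matrices $A$ with $0\leq A\leq\mathrm{Id}$ and $\tr A=k$. The tensor $S:=P+\frac{\bar s-\beta}k\mathrm{Id}$ satisfies $\D S=0$, and $A\cdot S\geq0$ for all $A\in\mathcal A$.

Let $\Pi$ be the projection onto the first $k$ principal directions at $q_i$. Solve the adjoint of the system $\D S=0$ backwards in time on $\Omega$, with zero boundary values and final value $\Pi\delta_{q_i}$. By the maximum principle the solution has the form $\Phi A$, where $\Phi>0$ is the scalar Green function and $A$ takes values in $\mathcal A$. The boundary term in Green's formula has a sign, because $A\cdot S\geq0$. So, for $-1\leq t<0$,
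\begin{equation}\label{eq:Green}
0\leq\int_\Omega\Phi\,A\cdot S\,d\mu_t\leq\Pi\cdot S(q_i)=\bar s-s(q_i)=o(\eps_i)\,.
\end{equation}

The fields $\Phi$ and $A$ converge smoothly in $\Omega\times(-1,0)$. By \eqref{eq:Green}, in the limit $A\cdot P=\beta$, and this is the minimum of $A'\cdot P$ over $A'\in\mathcal A$. Apply Hamilton's strong maximum principle \cite{Ha86} to $\Phi A$ and $\Phi(\mathrm{Id}-A)$. It gives a time at which the kernels of $A$ and $\mathrm{Id}-A$ are parallel, and hence invariant under the curvature operators $\kappa_j\kappa_l\,e_j\wedge e_l$. The range of $P$ has dimension at least $n-m\geq2$, so each kernel either contains this range or is orthogonal to it.

Since $0<A\cdot P<1=\tr P$, neither kernel contains the range. Both thus lie in $\ker P$, which has dimension at most $m$. In fact $\ker A=0$. Otherwise take a unit vector $V\in\ker A$, and a unit eigenvector $V'$ of $A$ with positive eigenvalue and $P(V',V')>0$. Adding a small multiple of $V\otimes V-V'\otimes V'$ to $A$ would lower $A\cdot P$ within $\mathcal A$.

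Consequently there is $\delta>0$ such that, on a fixed ball at that time and for large $i$, the eigenvalues $a_1\geq\dots\geq a_n$ of $A$ satisfy $a_n\geq\delta$ and $a_{m+1}\leq1-\delta$. Let $\Pi'$ project onto the first $m$ eigenvectors of $A$, and put $A_0=\Pi'+\beta(\mathrm{Id}-\Pi')$. Then $A-\delta A_0\in(1-\delta)\mathcal A$. Since $m(1-\beta)=\gamma_k$,
\[
A\cdot S\geq\delta A_0\cdot S=\delta\big(\bar s+(1-\beta)\Pi'\cdot P\big)\geq\delta\Big(\gamma-\frac{\gamma_k}2+o(1)\Big)\eps_i
\]
on this ball. This contradicts \eqref{eq:Green}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An94} B. Andrews, \emph{Contraction of convex hypersurfaces in Euclidean space}, Calc. Var. Partial Differential Equations 2 (1994).
\bibitem{An12} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).
\bibitem{AL} B. Andrews and M. Langford, \emph{Cylindrical estimates for hypersurfaces moving by convex curvature functions}, Anal. PDE 7 (2014).
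\bibitem{ALM} B. Andrews, M. Langford and J. McCoy, \emph{Convexity estimates for hypersurfaces moving by convex curvature functions}, Anal. PDE 7 (2014).
\bibitem{AV} S. Angenent and J. Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997).
\bibitem{BLL} T. Bourni, M. Langford and S. Lynch, \emph{Collapsing and noncollapsing in convex ancient mean curvature flow}, arXiv:2106.06339.
\bibitem{BLT} T. Bourni, M. Langford and G. Tinaglia, \emph{Convex ancient solutions to curve shortening flow}, arXiv:1903.02022.
\bibitem{BH} S. Brendle and G. Huisken, \emph{A fully nonlinear flow for two-convex hypersurfaces in Riemannian manifolds}, Invent. Math. 210 (2017).
\bibitem{Ch} L. Cheng, \emph{Local convexity and planarity estimates for mean curvature flow}, arXiv:2610.21903.
\bibitem{EH} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991).
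\bibitem{FM} A. Friedman and B. McLeod, \emph{Blow-up of positive solutions of semilinear heat equations}, Indiana Univ. Math. J. 34 (1985).
\bibitem{GS} Z. Gang and I. M. Sigal, \emph{Neck pinching dynamics under mean curvature flow}, arXiv:0708.2938.
\bibitem{Ha86} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).
\bibitem{Ha95a} R. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II (1995).
\bibitem{Ha95b} R. Hamilton, \emph{Harnack estimate for the mean curvature flow}, J. Differential Geom. 41 (1995).
\bibitem{HK} R. Haslhofer and B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017); arXiv:1304.0926.
\bibitem{Hu84} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984).
\bibitem{HS99} G. Huisken and C. Sinestrari, \emph{Convexity estimates for mean curvature flow and singularities of mean convex surfaces}, Acta Math. 183 (1999).
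\bibitem{HS09} G. Huisken and C. Sinestrari, \emph{Mean curvature flow with surgeries of two-convex hypersurfaces}, Invent. Math. 175 (2009).
\bibitem{Iv} T. Ivey, \emph{Ricci solitons on compact three-manifolds}, Differential Geom. Appl. 3 (1993).
\bibitem{La17} M. Langford, \emph{Sharp one-sided curvature estimates for mean curvature flow and applications}, arXiv:1701.05372.
\bibitem{La21} M. Langford, \emph{Local convexity estimates for mean curvature flow}, arXiv:2103.16728.
\bibitem{LL} M. Langford and S. Lynch, \emph{Sharp one-sided curvature estimates for fully nonlinear curvature flows and applications to ancient solutions}, arXiv:1704.03802.
\bibitem{Ly} S. Lynch, \emph{Convexity estimates for hypersurfaces moving by concave curvature functions}, arXiv:2007.07791.
\bibitem{MS} J. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).
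\bibitem{Tr} N. Trudinger, \emph{Pointwise estimates and quasilinear parabolic equations}, Comm. Pure Appl. Math. 21 (1968).
\bibitem{Wa} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. 173 (2011).
\bibitem{Wh} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).
\end{thebibliography}

\end{document}
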